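# CLT for the Sine-beta process in a random environment, and the threshold β = 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We place the one-dimensional log-gas in a stationary random potential that varies at the scale of the particle spacing. For every $\beta<4$ and weak disorder, we prove that almost surely the gas has an infinite volume limit, and that its linear statistics satisfy the central limit theorem of $\mathrm{Sine}_\beta$, with the same variance. We also show that $4$ is the threshold for the relevance of disorder: the exponent of the density oscillations survives weak disorder if $2<\beta<4$, and is changed by arbitrarily weak disorder if $\beta>4$. The proof is an induction on scales, combining DLR equations, a transport argument and Gaussian concentration.

## 1. Introduction

### 1.1. The log-gas in a random environment

Fix $\beta>0$ and a real function $v\in C_c^\infty(-\frac12,\frac12)$. Let $\xi$ be a white noise on $\mathbb R$. We write $\mathbb P,\mathbb E$ for its law and expectation. For $0\le\varepsilon\le1$, the *random potential* is $V=\varepsilon\, v*\xi$. On the circle $\mathbb T_N=\mathbb R/N\mathbb Z$, we define $V$ in the same way from the noise on $[-N/2,N/2)$, and we study
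$$d\mathsf P_N^V\propto\prod_{i<j}\Big|\sin\frac{\pi(x_i-x_j)}N\Big|^\beta\prod_{j=1}^Ne^{-V(x_j)}dx_j .$$
For $\varepsilon=0$ this is the circular $\beta$-ensemble, whose limit is the $\mathrm{Sine}_\beta$ process of intensity one [KS, VV].

For a point configuration $\mathcal C$ and a test function $\varphi$, let
$$\mathrm{Fluct}[\varphi]=\int\varphi\,(d\mathcal C-dx),\qquad\varphi_\ell=\varphi(\cdot/\ell),\qquad\|\varphi\|_{H^{1/2}}^2=\frac1{4\pi^2}\iint\Big(\frac{\varphi(x)-\varphi(z)}{x-z}\Big)^2dx\,dz .$$
Leblé [Le] proved that, under $\mathrm{Sine}_\beta$ and for $\varphi\in C^4_c$, the variable $\mathrm{Fluct}[\varphi_\ell]$ is asymptotically Gaussian with variance $\frac2\beta\|\varphi\|^2_{H^{1/2}}$.

We ask whether this behavior is stable under impurities. The density of the pure gas has an oscillating component, of amplitude $L^{-2/\beta}$ at scale $L$. The potential therefore acts with an effective strength $\varepsilon L^{1/2-2/\beta}$, and the criterion of Harris [Ha] predicts a threshold at $\beta=4$.

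### 1.2. Main results

Throughout, $\Delta=\min(1,2/\beta)$.

**Theorem 1 (Quenched CLT).** *Let $\beta<4$. There is $\varepsilon_0>0$ such that the following holds for $\varepsilon\le\varepsilon_0$.*

*(a) Almost surely, $\mathsf P^V_N$ converges as $N\to\infty$, in total variation on every bounded interval, to a point process $\mathrm{Sine}^V_\beta$.*

*(b) Almost surely, for every $\varphi\in C^2_c(\mathbb R)$, under $\mathrm{Sine}_\beta^V$,*
$$\mathrm{Fluct}[\varphi_\ell]\Longrightarrow\mathcal N\Big(0,\tfrac2\beta\|\varphi\|^2_{H^{1/2}}\Big)\qquad(\ell\to\infty).$$

*(c) Fix $b>0$. If $F,F'$ are bounded by $1$ and depend on the points in $[-b,b]$ and $[x-b,x+b]$ respectively, then their covariance under $\mathrm{Sine}^V_\beta$ satisfies $\mathbb E[\mathrm{Cov}(F,F')^2]^{1/2}\le|x|^{-2\Delta+o(1)}$.*

Part (b) comes from a quantitative estimate, valid at every temperature.

**Theorem 2.** *Let $\beta>0$ and $\delta\in(0,1)$. There are $\varepsilon_0,c>0$, and for each $\varphi\in C_c^2$ a constant $C$, with the following property. Suppose that $\varepsilon\le\varepsilon_0$, $\varepsilon^2\ell^{1-2\Delta+\delta}\le1$ and $N\ge\ell^2$. Then, with probability at least $1-C\ell^{-c}$, the law of $\mathrm{Fluct}[\varphi_\ell]$ under $\mathsf P_N^V$ is within $C\ell^{-c}$ of the Gaussian law above, in bounded Lipschitz distance.*

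To locate the threshold, let $U=\mathrm{diag}(e^{2\pi ix_j/N})$. Then $\operatorname{tr}U^N$ is the Fourier mode of the density at the mean spacing, and $\det U$ is the global phase of the configuration. Set
$$\mathsf B_N(\varepsilon)=\big|\mathbb E\,\mathrm{Cov}_{\mathsf P_N^V}(\operatorname{tr}U^N,\det U)\big|,$$
where the second argument of the covariance is conjugated. Without disorder, $\mathsf B_N(0)\sim\Gamma(1+2/\beta)N^{1-2/\beta}$ (see Section 7).

**Theorem 3 (The threshold).** *Let $\beta>2$ and assume $\hat v(2\pi)\neq0$.*

*(a) For every $\varepsilon>0$, we have $\mathsf B_N(\varepsilon)\le\sqrt N/(\varepsilon|\hat v(2\pi)|)$.*

*(b) For every $\delta\in(0,1)$ there is $\varepsilon_0>0$ such that $\mathsf B_N(\varepsilon)=N^{1-2/\beta+o(1)}$, uniformly over $\varepsilon\le\varepsilon_0$ with $\varepsilon^2N^{1-4/\beta+\delta}\le1$.*

Thus weak disorder leaves the exponent unchanged for $2<\beta<4$. For $\beta>4$, any disorder changes it, and the change occurs at the length $\varepsilon^{-2\beta/(\beta-4)+o(1)}$. We do not prove that the CLT itself fails beyond that length. The case $\beta=4$ at fixed $\varepsilon$, and strong disorder for $\beta<4$, also remain open.

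### 1.3. Strategy of the proof and connection with other works

**Strategy.** The transport method of [BLS, Le] does not apply to a fixed $V$, because moving $L$ particles by one unit can change their potential energy by $\varepsilon L$. The energy is also no longer convex. We use the transport only after averaging over $V$, and we control the fluctuations in $V$ through the influence $\omega_L$ of a boundary condition at scale $L$. There are two steps, which feed each other.

1. If $\varepsilon^2L\,\mathbb E\omega_L^2$ is small, then the free energy depends on a smooth external field as it would for a Gaussian field.
2. In that case the local phase of the configuration equidistributes between the scales $L$ and $L^{1+\eta}$, and $\omega$ is multiplied by $L^{-\eta\Delta+o(1)}$.

The induction continues at all scales when $2\Delta>1$, that is, when $\beta<4$.

**Other works.** CLTs for $\beta$-ensembles go back to Johansson [Jo]. Versions at small scales are in [Le, La, Pe], for potentials that are smooth at the macroscopic scale. The DLR equations of $\mathrm{Sine}_\beta$ were established in [DHLM], and uniqueness and tail triviality in [As, CL, AS]. Polynomial decay of correlations is proved in [DM, QV]. The exponent in Theorem 1(c) is the one predicted for the pure gas by Forrester and Haldane. None of these works allows microscopic disorder.

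Our model is a one-dimensional, long-range relative of the Cardy–Ostlund model [CO]. See [GS, CDFL] for rigorous results on related disordered height functions, and [Gi] for the Harris criterion in pinning models.

Several tools are borrowed. Conditioning on a noisy observation is stochastic localization [El], in the form used for the Polchinski flow [BBD]. Positive association of ordered particles is in [BKM]. Our a priori bound adapts the one-particle resampling argument of Ameur and Romero [AR]. The averaged transport is an approximate form of the statistical tilt symmetry of [SVBO]. Theorem 3(a) is an argument of Aizenman–Wehr type [AW].

**Plan.** Sections 2 and 3 introduce a massive gas and its a priori bounds. Sections 4 and 5 carry out the two steps above. The theorems are proved in Sections 6 and 7. Three proofs are postponed to Section 8.

### 1.4. Notation

Fix $\delta\in(0,1)$ and put $\kappa=\delta/100$, $\eta=\kappa/10$, $p=\lceil4/\eta\rceil$ and $q=p+2$. Constants may depend on $\beta,v,\delta$. The scale $L$ is always large, and
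$$\lambda=\log L,\qquad r_L=L\lambda^3,\qquad R_L=L\lambda^4,\qquad L'=L^{1+\eta},\qquad L_-=L^{1/(1+\eta)} .$$
We write $a\preceq b$ for $|a|\le C\lambda^Cb$. A quantity, or the probability of an event, is *negligible* if it is $O(e^{-c\lambda^2})$.

We let $B(x,r)=[x-r,x+r]$ and $\hat f(k)=\int fe^{-ikx}dx$. We fix a smooth even function $\chi$, nonincreasing on $\mathbb R_+$, with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$.

The circle $\mathbb T(x,r)$ is obtained by gluing the ends of the interval of length $\lceil10r\rceil$ centered at $x$. It carries the potential built from the noise on that interval. A circle of length $N$ is *tame* if $\|V\|_\infty\le\log N$ on it. This fails with probability $O(e^{-c\log^2N})$.

## 2. The massive log-gas

### 2.1. Height functions

A *height function* is $h(x)=n(x)-x$, where $n$ is right-continuous, integer-valued and increases by unit jumps. The jumps form a configuration $\mathcal C$, and $h'=\mathcal C-1$. Height functions on $\mathbb T_N$ are parametrized by the points $x_1<\dots<x_N<x_1+N$ of $\mathbb R$ at which $n$ reaches $1,\dots,N$. Let $dh$ be Lebesgue measure in these coordinates.

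Let $w$ be the multiple of the $2q$-fold convolution of $1_{[-1/2q,1/2q]}$ for which $\int_0^1sw(s)ds=\beta$. We split $\beta/x^2=J_L+m_L$, where
$$J_L(x)=\int_0^Lw(x/t)\frac{dt}{t^3},\qquad m_L(x)=\int_L^\infty w(x/t)\frac{dt}{t^3},\qquad\mu_L:=\int m_L=\frac{\hat w(0)}L .$$
Let $K_\infty$ be the Fourier multiplier $\beta\pi|k|$, and set
$$K_Lu=K_\infty u+m_L*u=\mu_Lu+\int J_L(\cdot-z)\,(u(\cdot)-u(z))\,dz,\qquad C_L=K_L^{-1}.$$

The kernel $J_L$ is even, nonincreasing in $|x|$, and supported in $[-L,L]$. The kernel $\mu_LC_L$ is the law of the associated Lévy process at an exponential time. It is therefore a symmetric unimodal probability density, and its mass outside $[-t,t]$ is at most $Ce^{-ct/L}$.

With $G(x)=-\beta\log|2\sin(\pi x/N)|$ and a field $y$ on $\mathbb T_N$, define
$$\mathsf P_{L,y}(dh)=\frac1{Z_L(y)}\exp\Big(-\sum_{i<j}G(x_i-x_j)-\sum_jV(x_j)-\tfrac12\langle h,m_L*h\rangle+\langle y,h\rangle\Big)dh .$$
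The function $W_L(y)=\log Z_L(y)-\frac12\langle y,C_Ly\rangle$ would be constant for a Gaussian field. The substitution $h\to h+1$ and differentiation give
$$W_L(y+\mu_L)=W_L(y),\qquad\partial_fW_L(y)=\mathsf P_{L,y}\big[\langle f,h-C_Ly\rangle\big].\tag{2.1}$$

Set $\|y\|_L=\max_{j\le p}L^{1+j}\|y^{(j)}\|_\infty$. A field $y$ has *level $A$* on a set, at scale $L$, if $\|y-\mu_Lc\|_L\le A$ there for some $c\in\mathbb R$. A pair $(y,\sigma)$, with $\sigma$ a height function, has level $A$ if moreover $|\sigma-c|\le A$ there.

### 2.2. DLR equations and monotonicity

Up to an additive constant, the energy in $\mathsf P_{L,y}$ equals
$$\lim_{\tau\to0}\Big[\frac14\iint_{|x-z|>\tau}J_L(x-z)(h(x)-h(z))^2-\frac{\beta N}2\log\frac1\tau\Big]+\int\Big(\frac{\mu_L}2h^2-yh\Big)+\sum_jV(x_j).\tag{2.2}$$
Indeed, with $\beta/x^2$ in place of $J_L$, Fourier expansion turns the first term into $\frac12\sum_{i,j}G^\tau(x_i-x_j)$. Here $G^\tau\to G$ away from $0$, and $G^\tau(0)-\beta\log(1/\tau)$ converges.

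The energy (2.2) has range $L$. Let $\gamma_I^{L,y,\sigma}$ be the conditional law of $h$ on an interval $I$, given $h=\sigma$ outside $I$. It depends only on $y$ and $V$ in $I$, and on $\sigma$ within distance $L$ of $I$. In particular, it does not depend on the ambient circle.

**Lemma 2.1.** *If $y\le\tilde y$ and $\sigma\le\tilde\sigma$, then $\gamma_I^{L,y,\sigma}$ is stochastically dominated by $\gamma_I^{L,\tilde y,\tilde\sigma}$.*

*Proof.* Replace $(h,\tilde h)$ by $(h\wedge\tilde h,h\vee\tilde h)$. This preserves the boundary conditions and the union of the two point sets. It does not increase the sum of the two energies (2.2). The two densities thus satisfy $f(h\wedge\tilde h)\tilde f(h\vee\tilde h)\ge f(h)\tilde f(\tilde h)$.

On a product of totally ordered measure spaces, this inequality implies domination, by the Holley–Preston theorem [Pr]. As coordinates we use the labelled positions clipped to $I$, with Lebesgue measure plus atoms at the endpoints. ∎

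### 2.3. Changing the scale

Let $M=m_L-m_{L'}$. This kernel is supported in $[-L',L']$, and
$$|M^{(j)}(x)|\le C(L+|x|)^{-2-j}\quad(j\le p),\qquad\hat M(k)\asymp L^{-1}(1+L|k|)^{-2q}.\tag{2.3}$$
Let $h\sim\mathsf P_{L',y'}$ on a circle of length at most $L^2$. Let $\zeta$ be an independent centered Gaussian field with covariance operator $M$, and put
$$Y=y'+M*h+\zeta .$$

**Lemma 2.2.** *Given $Y$, the law of $h$ is $\mathsf P_{L,Y}$. The law $Q$ of $Y$ satisfies $dQ\propto e^{W_L}d\Pi_a$, where $\Pi_a$ is Gaussian with mean and covariance*
$$a=y'+M*C_{L'}y',\qquad S=MK_LC_{L'} .$$

*Proof.* By the Cameron–Martin formula, the law of $Y$ given $h$ has density $\exp(\langle Y-y',h\rangle-\frac12\langle h,M*h\rangle)$ with respect to $\mathcal N(y',M)$. This proves the first claim. It also gives $dQ\propto Z_L(Y)\,d\mathcal N(y',M)$, and we complete the square. ∎

The first claim remains valid after conditioning $h$ outside an interval.

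The lemma also applies to $\mathsf P_N^V$, with $L'$ replaced by $\infty$ and $y'=0$. The pair $(h,Y)$ is then defined modulo $(1,\mu_L)\mathbb Z$. Under $\Pi$, the mean of $Y/\mu_L$ is uniform modulo $1$. It is independent of the other Fourier modes, which have covariance $S$.

By (2.3), the derivatives of order $j\le p+1$ of $\zeta$, and of $Y-a$ under $\Pi_a$, have variance $O(\lambda L^{-2-2j})$. Sobolev's inequality on intervals of length $L$ then gives, outside negligible events,
$$\|\zeta\|_L\le\lambda^3,\qquad\|Y-a\|_L\le\lambda^3\ \text{ under }\Pi_a.\tag{2.4}$$

## 3. A priori bounds

The following estimate holds for any bounded potential. It is proved in Section 8.1.

**Lemma 3.1 (Rigidity).** *Let $4L\le N\le L^2$, and let $y$ have level $A\preceq1$ on $\mathbb T_N$. For $t\ge\lambda^4+\lambda^2\|V\|_\infty$,*
$$\mathsf P_{L,y}\big(\|h-C_Ly\|_\infty>t\big)\le e^{-t/\lambda^2}.$$
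*The same holds for $\mathsf P_N^V$, with $\lambda=\log N$ and the mean of $h$ in place of $C_Ly$.*

A pair of level $A$ on $B(x,r+L)$ will always be extended to $\mathbb T(x,r)$, with level $O(A)$, without changing its kernel on $B(x,r)$. The values of $C_Ly$ on $B(x,r/4)$ depend negligibly on the extension.

**Lemma 3.2.** *Let $r\in\{r_L,R_L\}$ and let $\mathbb T(x,r)$ be tame. Let $(y,\sigma)$ have level $A\in[\lambda^4,\lambda^9]$ on $B(x,r+L)$. There are fields $y^\pm$ of level $O(A)$ such that:*

- *$C_L(y^\pm-y)$ is negligible on $B(x,r/4)$;*
- *$h^\pm\sim\mathsf P_{L,y^\pm}$ and $h\sim\gamma^{L,y,\sigma}_{B(x,r)}$ can be coupled so that $h^-\le h\le h^+$ outside a negligible event.*

*In particular, outside a negligible event, $(y,h)$ has level $O(A)$, and $h-C_Ly=O(\lambda^4)$ on $B(x,r/4)$.*

*Proof.* Take $y^\pm=y\pm C_1A\mu_L\big(1-\chi(3(\cdot-x)/r)\big)$, with $C_1$ large. Up to negligible errors, $C_L(y^\pm-y)$ equals $0$ on $B(x,r/4)$ and $\pm C_1A$ outside $B(x,r)$. By Lemma 3.1, $h^-\le\sigma\le h^+$ outside $B(x,r)$, except on a negligible event. Condition on these exteriors and apply Lemma 2.1. ∎

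**Lemma 3.3 (Descent).** *Let $\lambda^4\le A\le\lambda^8$. On a tame circle of length in $[10r_{L'},L^2]$, assume one of the following:*

1. *$h\sim\mathsf P_{L',y'}$, where $y'$ has level $A$ at scale $L'$, and $x$ is any point;*
2. *the circle is $\mathbb T(x,R_{L'})$ and $h\sim\gamma^{L',y',\sigma'}_{B(x,R_{L'})}$, where $(y',\sigma')$ has level $A$ at scale $L'$.*

*Then, outside a negligible event, $(Y,h)$ has level $O(\lambda^4)$ at scale $L$ on $B(x,6R_L)$, and level $O(A)$ on the whole circle.*

*Proof.* Let $c=C_{L'}y'(x)$. By Lemmas 3.1 and 3.2, we have $h-c=O(A)$ everywhere, and
$$|h(z)-c|\le C\lambda^4+CA|z-x|/L'\quad\text{on }B(x,2L').$$
Write $Y-\mu_Lc=(y'-\mu_{L'}c)+M*(h-c)+\zeta$, and use (2.3) and (2.4). ∎

A kernel $\gamma^{L,y,\sigma}_{B(x,R_L)}$ is *regular* if $(y,\sigma)$ has level $\lambda^5$ on $B(x,R_L+L)$.

**Definition (Influence).** Let $\omega_{L,b}(x)$ be the supremum, over pairs of regular kernels, of the total variation distance between their point configurations in $B(x,b)$. We omit $b$ when $b=2$, and $x$ when $x=0$.

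This variable depends only on the noise in $B(x,R_L+1)$.

**Corollary 3.4.** *Outside a negligible event for $\xi$, the following holds for all $N\ge10R_L$. The restriction of $\mathsf P_N^V$ to $B(0,R_L)$ is, up to a negligible error in total variation, a mixture of regular kernels at scale $L$.*

*Proof.* Let $L_k=L^{(1+\eta)^k}$. We may assume that all the circles $\mathbb T_N$ and $\mathbb T(0,R_{L_k})$ are tame. Take the largest $k$ with $10R_{L_k}\le N$, so that $N\le L_k^2$. Lemmas 2.2 and 3.1 for $\mathsf P^V_N$ give the claim at scale $L_k$. Now apply Lemma 3.3 $k$ times. The sum of the errors is negligible. ∎

## 4. The free energy and good points

**Definition.** A point $x$ is *$L$-good* if $\mathbb T(x,r_L)$ is tame and, on this circle, $|W_L(y)-W_L(\tilde y)|\le L^{-4\kappa}$ for all $y,\tilde y$ of level $\lambda^7$.

This property depends only on the noise in $B(x,5r_L+1)$.

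### 4.1. Points are often good

We work on $\mathbb T(0,r_L)$. By (2.1), it is enough to consider $\mathcal Y=\{y:\|y\|_L\le2\lambda^7\}$. If the circle is tame, Lemma 3.3 shows that, for all $z$ and all $y,\tilde y\in\mathcal Y$, the point configurations in $B(z,2)$ satisfy
$$d_{TV}(\mathsf P_{L,y},\mathsf P_{L,\tilde y})\le\omega_{L_-}(z)+\text{negligible}.\tag{4.1}$$
The transport argument, given in Section 8.2, yields the following.

**Lemma 4.1.** *For $y\in\mathcal Y$, we have $\mathbb E[W_L(y)-W_L(0)]\preceq L^{-1}+\varepsilon^2\,\mathbb E\,\omega_{L_-}$.*

**Proposition 4.2.** *If $\varepsilon^2\,\mathbb E\,\omega_{L_-}^2\le L_-^{-1-\delta/2}$, then a given point is $L$-good with probability at least $1-L^{-\kappa}$.*

*Proof.* Let $X_y=W_L(y)-W_L(0)$ and $O_z=\sum_jv(x_j-z)$. The derivative of $X_y$ with respect to the noise is
$$D_zX_y=-\varepsilon\big(\mathsf P_{L,y}[O_z]-\mathsf P_{L,0}[O_z]\big).$$
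We always have $O_z=O(r_L)$, and $O_z\preceq1$ outside negligible events. By (4.1),
$$\mathbb E\sup_{y\in\mathcal Y}\int|D_zX_y|^2dz\preceq L\cdot L_-^{-1-50\kappa}\le L^{-44\kappa}.$$

The set $\mathcal Y$ has a $\tau$-net $\mathcal Y_\tau$ for the norm $L\|\cdot\|_\infty$, with $\log|\mathcal Y_\tau|\preceq1/\tau$. By (2.1) and Lemma 3.1, passing to this net changes $\mathbb E\sup|X_y|$ by $\preceq\tau$.

The Maurey–Pisier inequality [Pi] states that $\mathbb E\Psi(X-\mathbb EX)\le\mathbb E\Psi(\frac\pi2\langle DX,\xi'\rangle)$. Here $X$ is a Lipschitz vector-valued function of $\xi$, the function $\Psi$ is convex, and $\xi'$ is an independent copy of $\xi$. We apply it to the maximum norm, and bound the maximum of Gaussian variables conditionally on $\xi$:
$$\mathbb E\max_{\mathcal Y_\tau}|X_y-\mathbb EX_y|\preceq\tau^{-1/2}L^{-22\kappa}.$$
Lemma 4.1 gives $\mathbb EX_y\preceq L^{-1/2}$. With $\tau=L^{-14\kappa}$, we obtain $\mathbb E\sup_{\mathcal Y}|X_y|\preceq L^{-14\kappa}$. Markov's inequality concludes. ∎

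### 4.2. Consequences of goodness

**Lemma 4.3.** *Let $x$ be $L$-good. Let $\gamma,\tilde\gamma$ be the kernels on $B(x,r_L)$ of two pairs $(y,\sigma)$, $(y,\tilde\sigma)$ of level $O(\lambda^6)$.*

*(a) If $f$ is supported in $B(x,2L)$ and $\|f\|_L\le1$, then $\gamma[\langle f,h-C_Ly\rangle]\preceq L^{-2\kappa}$.*

*(b) There is a coupling of $\gamma$ and $\tilde\gamma$ under which $\int_{B(x,2L)}|h-\tilde h|$ has mean $\preceq L^{1-2\kappa}$.*

*Proof.* Take $y^\pm$ from Lemma 3.2, the same for both pairs. For any $f$ with $\|f\|_L=O(1)$ and $0<t\le1$, convexity of $\log Z_L$ and goodness give
$$\mathsf P_{L,y^\pm}[\langle f,h-C_Ly^\pm\rangle]\le\tfrac t2\langle f,C_Lf\rangle+L^{-4\kappa}/t .$$
Take $t=L^{-2\kappa}$, and apply this to $f$ and $-f$. The left side is then $\preceq L^{-2\kappa}$.

The ordering $h^-\le h\le h^+$ proves the bound in (a) for nonnegative $f$ supported in $B(x,4L)$. For a general $f$, write $f=(f+f_0)-f_0$, where $f_0=L^{-1}\chi((\cdot-x)/2L)$.

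For (b), couple both $h$ and $\tilde h$ below the same $h^+$. Then test $|h-\tilde h|\le(h^+-h)+(h^+-\tilde h)$ against $f_0$. ∎

**Lemma 4.4 (Decoupling).** *Let $x_-,x_+$ be $L$-good, with $x_+-x_-\ge3r_L$, and let $I=[x_--r_L,x_++r_L]$. Let $\nu,\tilde\nu$ be laws of height functions whose conditional laws on $I$ are $\gamma_I^{L,y,\cdot}$, for the same $y$ and $V$. Assume that under both laws, outside a negligible event, $(y,h)$ has level $O(\lambda^6)$ within distance $L$ of $I$. Then the laws of $h$ on $[x_-+L,x_+-L]$ differ by at most $L^{-\kappa}$ in total variation.*

*Proof.* Sample the exteriors of the two intervals $B(x_\pm,r_L)$, and use the coupling of Lemma 4.3(b) in each interval. Independently, choose $a_\pm$ uniformly in $B(x_\pm,L)$. Put $I_0=[a_-,a_+]$ and $\tau=L^{-2\kappa}$.

The difference $h-\tilde h$ is integer-valued. So, outside an event of probability $\preceq\tau$, the two heights agree at $a_\pm$ and have no jump within distance $\tau$ of $a_\pm$. Restricted to this good event, the variable
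$$X=\int_{0<\operatorname{dist}(z,I_0)\le L}\frac{|h-\tilde h|(z)}{\operatorname{dist}(z,I_0)}\,dz$$
has mean $\preceq\tau\log(L/\tau)$.

The two conditional laws on $I_0$ then live on the same space. By (2.2), their log-density ratio at an interior configuration $g$ is, up to a constant,
$$\iint_{I_0\times I_0^c}J_L(x-z)\,g(x)\,(h-\tilde h)(z)\,dx\,dz .$$
Its oscillation over configurations of level $O(\lambda^6)$ is $\preceq X$. The distance between the conditional laws is at most this oscillation, plus the masses they give to the remaining configurations. Averaging gives a total $\preceq\tau$. ∎

On each circle of length $N$ used below, we fix a *grid*: a set of $O(N/L)$ points, containing $\pm3R_L$, that comes within distance $L$ of every point.

**Lemma 4.5.** *On a tame circle of length $N\in[10R_L,L^{1+2\eta}]$, let $\|y\|_L,\|\tilde y\|_L=O(\lambda^6)$. If every grid point within $2L$ of the support of $y-\tilde y$ is $L$-good, then $|W_L(y)-W_L(\tilde y)|\le L^{-\kappa}$.*

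*Proof.* Integrate (2.1) along the segment from $y$ to $\tilde y$, and split $y-\tilde y$ with a partition of unity at scale $L$. For each piece, condition outside $B(x,r_L)$, where $x$ is the corresponding grid point. Lemmas 3.1 and 4.3(a) bound the total by $\preceq(N/L)L^{-2\kappa}$. ∎

Suppose that all the grid points are good, and that $y'$ has level $O(\lambda^5)$. Both $Q$ and $\Pi_a$ are carried by fields of level $\lambda^6$, up to negligible mass. Hence
$$d_{TV}(Q,\Pi_a)\le2L^{-\kappa}.\tag{4.2}$$
The same holds when Lemma 2.2 is applied to $\mathsf P_N^V$.

## 5. Comparison of boundary conditions

We work on $\mathbb T'=\mathbb T(0,R_{L'})$, and write $R=R_L$, $\rho=5R$, $\mu=\mu_L$ and $\|g\|_S^2=\langle g,S^{-1}g\rangle$. The next lemma is proved in Section 8.3.

**Lemma 5.1.** *(a) There is a smooth function $e$, equal to $\mu$ on $B(0,\rho)$, with $\|e\|_L=O(1)$ and*
$$\mathsf s^2:=\|e\|_S^{-2}=(\eta+o(1))\frac{\lambda}{\beta\pi^2}.$$

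*(b) Let $\|y'\|_{L'}=O(\lambda^5)$. Applying the Fourier multiplier $\chi(Lk)$ to $y'$ preserves this bound, and changes $y'$ uniformly by $\preceq L^{-4}/L'$. After this smoothing, the mean $a$ and the function $g=\chi(\cdot/\rho)(a-a(0))$ satisfy*
$$\|a\|_L=O(\lambda^5),\qquad\|g\|_L+\|g\|_{L^1}+\|g\|_S+|a(0)/\mu-C_{L'}y'(0)|\preceq L^{-\eta}.$$

Under $\Pi_a$ we can write
$$Y=a+\theta e+Z,\qquad\theta=\mathsf s^2\langle S^{-1}e,Y-a\rangle\sim\mathcal N(0,\mathsf s^2).\tag{5.1}$$
Here $Z$ is independent of $\theta$, and its law does not depend on $a$. The density of $\theta$ modulo $1$ is
$$\Theta(t)=\sum_{n\in\mathbb Z}e^{-2\pi^2n^2\mathsf s^2}e^{2\pi int}=1+O\big(L^{-2\eta/\beta+o(1)}\big).\tag{5.2}$$
This is the source of the exponent $2/\beta$.

**Proposition 5.2.** *Fix $b$. If the conclusion of Proposition 4.2 holds at the scales $L$ and $L'$, then*
$$\mathbb E\,\omega_{L',b}^2\le L^{-2\eta\Delta+o(1)}\,\mathbb E\,\omega_{L,b}^2+L^{-3}.$$

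*Proof.* Let $\mathcal G$ be the event that $\pm R_{L'}/2$ are $L'$-good, and that all grid points of $\mathbb T'$ outside $B(0,2R)$ are $L$-good. Then $\mathbb P(\mathcal G^c)\le L^{-8\eta}$. Moreover, $\mathcal G$ is independent of $\omega_{L,b}$, because they involve disjoint parts of the noise.

We may assume that $\mathbb T'$ is tame. Put $\bar\omega=\omega_{L,b}+L^{-3}$. By Lemma 3.3, $\omega_{L',b}\le\bar\omega$. It is therefore enough to show that
$$\omega_{L',b}\le L^{-\eta\Delta+o(1)}\bar\omega\quad\text{on }\mathcal G,\tag{5.3}$$
up to an additive error $O(L^{-3})$.

Let $O\in[0,1]$ be a function of the points in $B(0,b)$. Its means under regular kernels at scale $L$ lie in some interval $[c_0,c_0+\omega_{L,b}]$.

**Step 1: removing the boundary condition.** Let $\gamma'$ be a regular kernel at scale $L'$, with field $y'$. Under both $\gamma'$ and $\mathsf P_{L',y'}$, the mean of $O$ equals the mean of
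$$h\mapsto\text{the average over }\zeta\text{ of }\gamma^{L,Y,h}_{B(0,R)}[O].$$
This function depends only on $h$ in $B(0,2L')$. By Lemma 3.3, it is within $\bar\omega$ of $c_0$ outside negligible events. Lemma 4.4, at scale $L'$ and at the points $\pm R_{L'}/2$, gives
$$|\gamma'[O]-\mathsf P_{L',y'}[O]|\le CL^{-\kappa}\bar\omega .$$

After an integer shift of the heights, $\|y'\|_{L'}=O(\lambda^5)$. We smooth $y'$ as in Lemma 5.1(b). By Lemma 3.1, this changes $\mathsf P_{L',y'}[O]$ by at most $L^{-3}$.

Let $f(Y)=\mathsf P_{L,Y}[O]$. It remains to compare $Q_1[f]$ and $Q_2[f]$, where $Q_i\propto e^{W_L}\Pi_{a_i}$ come from two smoothed fields.

**Step 2: locality.** Let $\mathcal R$ be the set of $Y$ with $\|Y\|_L\le\lambda^6$ that have level $\lambda^{9/2}$ on $B(0,\rho)$. For $Y\in\mathcal R$, Lemma 3.1 shows that the conditional law of $\mathsf P_{L,Y}$ on $B(0,R)$ is regular outside a negligible event. Hence $F:=f-c_0+2\bar\omega$ takes values in $[\bar\omega,4\bar\omega]$ on $\mathcal R$.

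Let $\Phi$ denote either $Fe^{W_L}$ or $e^{W_L}$. Periodicity, Lemma 4.5, and Lemma 4.4 at the points $\pm3R$ show that
$$\Phi(\tilde Y)=(1+O(L^{-\kappa}))\,\Phi(Y)\tag{5.4}$$
whenever $Y,\tilde Y\in\mathcal R$ differ on $B(0,\rho)$ by a constant in $\mu\mathbb Z$. No goodness is needed in $B(0,2R)$.

**Step 3: typical fields.** Let $g=g_1-g_2$, with $g_i$ as in Lemma 5.1(b). Then $a_1-g-a_2$ equals a constant $\mu\tau$ on $B(0,\rho)$. For a smooth function $u$, put $X_u=\langle S^{-1}u,Y-a_1\rangle$. The Cameron–Martin formula gives
$$Q_1[1_{\mathcal R}\,e^{X_u}]=e^{\|u\|_S^2/2}\,Q_1\big[1_{\mathcal R}(Y+u)\,e^{W_L(Y+u)-W_L(Y)}\big].$$
For $u=\pm e$, the right side is $O(1)$, by periodicity and Lemma 4.5. For $u=\pm L^\eta g$, it is at most $\exp(\lambda^C)$, by (2.1) and Lemma 3.1.

Together with Lemma 3.3, this shows that, for $C$ large, $Q_1$ is carried up to negligible mass by
$$\mathcal R_0=\{Y\in\mathcal R:\ \|Y\|_L\le C\lambda^5,\ |X_e|\le\lambda^2,\ |X_g|\le\lambda^CL^{-\eta}\}.$$
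On $\mathcal R_0$, the density of $\Pi_{a_1}$ with respect to $\Pi_{a_1-g}$ is $1+O(L^{-\eta+o(1)})$.

**Step 4: averaging the phase.** Use (5.1) for $\Pi_{a_1-g}$ and $\Pi_{a_2}$, with the same $Z$:
$$Y=a_1-g+\theta e+Z,\qquad\tilde Y=a_2+\tilde\theta e+Z .$$
Suppose that $Y\in\mathcal R_0$, so that $\theta=O(\lambda^3)$. If $\tilde\theta\in\theta+\tau+\mathbb Z$ and $|\tilde\theta|\le\lambda^2$, then $\tilde Y\in\mathcal R$ and (5.4) applies.

Let $\Phi^*(t,Z)$ be the supremum of $\Phi(Y)1_{\mathcal R_0}(Y)$ over $\theta\in t+\mathbb Z$. The Gaussian weight of $|\tilde\theta|>\lambda^2$ is negligible, so
$$\int_{\mathcal R_0}\Phi\,d\Pi_{a_1-g}\le E_Z\int_0^1\Theta(t)\,\Phi^*(t,Z)\,dt,$$
$$\int_{\mathcal R}\Phi\,d\Pi_{a_2}\ge(1-CL^{-\kappa})\,E_Z\int_0^1\Theta(t+\tau)\,\Phi^*(t,Z)\,dt .$$
By (5.2) and Step 3, and since $F\asymp\bar\omega$ on $\mathcal R$,
$$\int_{\mathcal R}\Phi\,d\Pi_{a_1}\le\big(1+L^{-\eta\Delta+o(1)}\big)\int_{\mathcal R}\Phi\,d\Pi_{a_2}.$$
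The indices $1$ and $2$ can be exchanged. Dividing the estimates for the two choices of $\Phi$ gives $|Q_1[f]-Q_2[f]|\le L^{-\eta\Delta+o(1)}\bar\omega$. This proves (5.3). ∎

**Corollary 5.3.** *There is $\varepsilon_0>0$ with the following property. If $\varepsilon\le\varepsilon_0$ and $\varepsilon^2X^{1-2\Delta+\delta}\le1$, then for all large $L\le X$ the conclusion of Proposition 4.2 holds at the scales $L$ and $L'$. Moreover, for fixed $b$, uniformly in $\varepsilon$ and $X$,*
$$\mathbb E\,\omega_{L,b}^2\le L^{-2\Delta+o(1)}.\tag{5.5}$$

*Proof.* Fix a large $L_0$ and let $C_0=L_0^4$. We prove by induction that
$$\mathbb E\,\omega_L^2\le C_0L^{-2\Delta+\delta/4}\qquad(L_0\le L\le X).\tag{5.6}$$
This is trivial for $L\le L_0^{(1+\eta)^2}$, since $\omega_L\le1$.

For $L\le X$ we have $\varepsilon^2L^{1-2\Delta+\delta}\le1$. Hence (5.6) implies, for $\varepsilon_0$ small,
$$\varepsilon^2L^{1+\delta/2}\,\mathbb E\,\omega_L^2\le C_0\min(L^{-\delta/4},\varepsilon_0^2L^2)\le1 .$$
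So (5.6) at $L_-$ and $L$ allows us to apply Proposition 4.2 at $L$ and $L'$. Proposition 5.2 then gives (5.6) at $L'$, which closes the induction. Iterating Proposition 5.2 for a given $b$ yields (5.5). ∎

## 6. Proof of the central limit theorem

### 6.1. Proof of Theorem 2

Let $\ell\in[L^{1+\eta/3},L^{1+2\eta/3}]$ and $N\ge10R_{L'}$. The latter condition follows from $N\ge\ell^2$. By Corollary 5.3, outside an event of probability $O(L^{-8\eta})$, all of the following hold:

- the conclusion of Corollary 3.4 holds at scale $L'$, and $\mathbb T'$ is tame;
- the points $\pm R_{L'}/2$ are $L'$-good;
- all the grid points of $\mathbb T'$ are $L$-good.

The exceptional event does not depend on $\varphi$, $\ell$ or $N$.

By Corollary 3.4 and Lemma 4.4, it is enough to prove the estimate under $\mathsf P_{L',y'}$ on $\mathbb T'$, uniformly over $y'$ of level $O(\lambda^5)$. Put $f=-\varphi_\ell'$, so that $\mathrm{Fluct}[\varphi_\ell]=\langle f,h\rangle$. Let
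$$X=\frac{\langle f,Y-y'\rangle}{\hat M(0)}=\frac{\langle M*f,h\rangle+\langle f,\zeta\rangle}{\hat M(0)} .$$
By (2.3), $\|M*f/\hat M(0)-f\|_{L^1}\preceq L/\ell$, and $\langle f,\zeta\rangle/\hat M(0)$ has variance $O(L/\ell)$. Since $\int f=0$, Lemma 3.1 gives $X-\mathrm{Fluct}[\varphi_\ell]\preceq\sqrt{L/\ell}$ outside a negligible event.

By (4.2), we may compute the law of $X$ under $\Pi_a$, where it is Gaussian. Its mean is
$$\langle\varphi_\ell,M*(C_{L'}y')'\rangle/\hat M(0)\preceq\ell/L' .$$
Its variance is $\langle f,Sf\rangle/\hat M(0)^2$. The symbols satisfy
$$\frac{\hat S(k)}{\hat M(0)^2}=\frac{1+O(L|k|+L^{-\eta})}{\hat K_{L'}(k)},\qquad0\le\frac1{\beta\pi|k|}-\frac1{\hat K_{L'}(k)}\le\frac C{k^2L'} .$$
The variance is therefore
$$\frac1{2\pi^2\beta}\int|k||\hat\varphi(k)|^2dk+O\Big(\frac L\ell+\frac\ell{L'}\Big)=\frac2\beta\|\varphi\|^2_{H^{1/2}}+O(L^{-\eta/3}).$$
Every error is bounded by a negative power of $\ell$. ∎

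### 6.2. Proof of Theorem 1

Since $\beta<4$, we can choose $\delta<2\Delta-1$. Corollary 5.3 then applies at all scales.

(a) By Corollary 3.4, the restrictions to $B(0,b)$ of the measures $\mathsf P^V_N$, for $N\ge10R_L$, are within $\omega_{L,b}$ of each other, up to negligible errors. Apply (5.5) and the Borel–Cantelli lemma along dyadic $L$.

(b) Apply Section 6.1 along a sequence with $L_{k+1}=L_k^{1+\eta/4}$. The corresponding ranges of $\ell$ cover a half-line, and the exceptional probabilities are summable. The estimates pass to the limit $N\to\infty$ by (a).

(c) Choose $L$ with $3R_L=|x|$. Apply Corollary 3.4 at scale $L'$, and then Lemma 3.3. Up to negligible errors, the joint law on $B(0,R_L)$ and $B(x,R_L)$ is a mixture of products of two regular kernels. Hence the covariance is at most $4\,\omega_{L,b}(0)\,\omega_{L,b}(x)$, plus a negligible term. The two factors are independent, and (5.5) concludes. ∎

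## 7. Proof of Theorem 3

Here $\Delta=2/\beta<1$, and we write $D=\det U$.

The Jack polynomials of parameter $\Delta$ are orthogonal for the circular ensemble, and $D$ is the one indexed by $(1^N)$. Its coefficient in the power sum $\operatorname{tr}U^N$ has modulus $\Delta N!/\prod_{j=0}^{N-1}(\Delta+j)$; see [Ma, VI.10]. This number is $\mathsf B_N(0)$, which gives the asymptotics stated in Section 1.2.

### 7.1. The upper bound

With $O_z=\sum_jv(x_j-z)$, we have $\int e^{2\pi iz}O_z\,dz=\hat v(2\pi)\operatorname{tr}U^N$. Gaussian integration by parts gives
$$\mathbb E\Big[\mathsf P_N^V[\bar D]\int_{\mathbb T_N}e^{2\pi iz}\xi(dz)\Big]=-\varepsilon\,\hat v(2\pi)\,\mathbb E\,\mathrm{Cov}(\operatorname{tr}U^N,D).$$
The left side has modulus at most $\sqrt N$. This proves (a).

### 7.2. Persistence of the first harmonic

Let $O=O_0$. By rotation invariance, $|\hat v(2\pi)|\,\mathsf B_N(\varepsilon)=N\,|\mathbb E\,\mathrm{Cov}(O,D)|$. Since $O\preceq1$ outside negligible events, our estimates for bounded observables apply to $O$, up to powers of $\lambda$. By Corollary 5.3, at all scales $L\le N$,
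$$\Omega_L:=(\mathbb E\,\omega_L^2)^{1/2}+L^{-2}\le L^{-\Delta+o(1)}.$$

On $\mathbb T(0,R_L)$, let $F_L(y)=\mathbb E\,\mathsf P_{L,y}[O]$. Let $b_L$ and $z_L$ be the Fourier coefficients of order $0$ and $1$ of the periodic function $c\mapsto F_L(\mu_Lc)$. Define the remainder $E_L$ by
$$F_L(y)=b_L+2\operatorname{Re}\big(z_Le^{2\pi iC_Ly(0)}\big)+E_L(y).$$
Let $d_L$ be the supremum of $|E_L(y)|$ over fields of level $\lambda^{9/2}$. For these fields, $F_L-b_L\preceq\Omega_L$. In particular, $|z_L|\le L^{-\Delta+o(1)}$.

**Step 1: a linear recursion.** Let $y'$ on $\mathbb T'$ have level $O(\lambda^{9/2})$. We shift and smooth it as in Section 5. Outside a negligible event, which we ignore, $Y$ has level $O(\lambda^4)$ on $B(0,\rho)$. Cut off $Y-Y(0)$ between the distances $4R$ and $4R+L$, and add $Y(0)$ back. This gives a field $Y^\flat$ of level $O(\lambda^4)$ on $\mathbb T(0,R_L)$.

When all the grid points are good, (4.2) and Lemma 4.4 give
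$$\mathsf P_{L',y'}[O]-\int\mathsf P_{L,Y^\flat}[O]\,d\Pi_a\preceq L^{-\kappa}\bar\omega .$$
The opposite event has probability at most $L^{-8\eta}$, and on it the difference is $\preceq\bar\omega$. By the Cauchy–Schwarz inequality,
$$F_{L'}(y')=\int F_L(Y^\flat)\,d\Pi_a+O(L^{-3\eta}\Omega_L).\tag{7.1}$$

**Step 2: the remainder.** Let $\Psi$ be a bounded function of $Y$ on $B(0,\rho)$, invariant under $Y\to Y+\mu$. Replacing $a$ by $a-g$ costs at most $\|g\|_S$ in total variation. Then (5.1) and (5.2) give, with $\Delta_2=\min(1,4\Delta)>\Delta$,
$$\int\Psi\,d\Pi_a=\psi_0+2\operatorname{Re}\big(\psi_1e^{2\pi iC_{L'}y'(0)}\big)+O\big(L^{-\eta\Delta_2+o(1)}\|\Psi\|_\infty\big).\tag{7.2}$$
Here $\psi_0$ and $\psi_1$ do not depend on $y'$, and $|\psi_1|\le L^{-\eta\Delta+o(1)}\|\Psi\|_\infty$.

Taking $\Psi=F_L(Y^\flat)-b_L$ yields $d_{L'}\le L^{-\eta\Delta_2+o(1)}\Omega_L$. Thus, with $\alpha=\eta(\Delta_2-\Delta)/2$, we have $d_L\le L^{-\Delta-\alpha}$ for large $L$.

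**Step 3: the amplitude.** Take $y'=\mu_{L'}c$. Under $\Pi_a$, the variable $C_LY(0)$ is Gaussian with mean $c$ and variance
$$\frac1{|\mathbb T'|}\sum_k\Big(\frac1{\hat K_{L'}(k)}-\frac1{\hat K_L(k)}\Big)=\frac{\eta\lambda}{\beta\pi^2}+O(1).$$
It differs negligibly from $C_LY^\flat(0)$. In (7.1), we integrate the first harmonic exactly, and apply (7.2) to $E_L(Y^\flat)$. For $A_L=L^\Delta|z_L|$, this gives
$$A_{L'}\ge c_1A_L-L^{-\alpha/2},\tag{7.3}$$
with a constant $c_1>0$.

**Step 4: back to the log-gas.** Let $N=\lceil10R_L\rceil$, and apply Lemma 2.2 to $\mathsf P^V_N$. Denote spatial means by $h_{\rm av}$ and $Y_{\rm av}$. The variable $e^{-2\pi ih_{\rm av}}$ is a constant multiple of $D$. Also, $Y_{\rm av}/\mu-h_{\rm av}$ is a Gaussian variable independent of $h$, of variance $1/(\mu N)=o(1)$. Hence
$$|\mathbb E\,\mathrm{Cov}(O,D)|=e^{2\pi^2/(\mu N)}\,\big|\mathbb E\,\mathrm{Cov}_Q\big(\mathsf P_{L,Y}[O],\,e^{2\pi iY_{\rm av}/\mu}\big)\big| .$$

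As in Step 1, replacing $Q$ by $\Pi$ costs $O(L^{-3\eta}\Omega_L)$. Under $\Pi$, the variable $Y_{\rm av}/\mu$ is uniform modulo $1$. It is independent of $C_LY(0)-Y_{\rm av}/\mu$, which is a centered Gaussian of variance $O(\log\lambda)$. Therefore
$$|\mathbb E\,\mathrm{Cov}(O,D)|=L^{-\Delta}\big(c_LA_L+O(L^{-\alpha})\big),\qquad\lambda^{-C}\le c_L\le2 .\tag{7.4}$$

**Conclusion.** For $\varepsilon=0$, (7.4) and the exact value of $\mathsf B_N(0)$ show that $A_L$ is bounded below for large $L$. Fix a large $L_1$. By continuity in $\varepsilon$ at bounded scales, we may decrease $\varepsilon_0$ so that $A_L\ge L^{-\alpha/4}$ on $[L_1,L_1^{1+\eta}]$.

By (7.3), this bound passes from $L$ to $L'$, and $A_{L'}\ge c_1A_L/2$. Any scale $L$ is reached in $O(\log\lambda)$ steps, so $A_L\ge\lambda^{-C}$. We also know that $A_L\le L^{o(1)}$. Part (b) now follows from (7.4). ∎

## 8. Auxiliary proofs

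### 8.1. Proof of Lemma 3.1

Put $u=h-C_Ly$, $H=\|u\|_\infty$, $\mu=\mu_L$ and $s=y-m_L*h$. Then $\|s^{(j)}\|_\infty\le C(H+A)L^{-1-j}$ for $j=0,1$. Let $U_0$ be a primitive of $s$ on $\mathbb R$.

Let $\mathsf p$ be the periodized Poisson kernel at height $1$, and let $\tilde G=G*\mathsf p=-\beta\log|1-e^{2\pi i(x+i)/N}|$. Then $\tilde G\le G+\beta\pi/N$ and $|\tilde G|\le C\lambda$. Define
$$U_j(z)=U_0(z)+\sum_{i\ne j}G(z-x_i),\qquad\tilde U(z)=U_0(z)+\sum_i\tilde G(z-x_i).$$

**Moving one particle.** Move $x_j$ to $z$, where $|z-x_j|\le3N$. This changes $h$ by the periodization of $-1_{[x_j,z)}$, oriented in the natural way. The change $\mathcal E_j(z)$ in energy satisfies
$$\mathcal E_j(z)\le U_j(z)-U_j(x_j)+C\mu|z-x_j|+2\|V\|_\infty .$$
Translating one particle preserves $dh$. So $\sum_j\int_{|z-x_j|\le3N}e^{-\mathcal E_j(z)}dz$ has mean $6N^2$. Outside an event of probability $e^{-t/\lambda^2}$, it is at most $6N^2e^{t/\lambda^2}$.

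Apply Jensen's inequality with the density $\mathsf p(\cdot-a)$ on $B(a,N/2)$, whose first absolute moment about $a$ is $O(\lambda)$. For every $j$ and $|a-x_j|\le2N$, we obtain
$$U_j(x_j)\le\tilde U(a)+C\Lambda+C\mu|a-x_j|,\qquad\Lambda:=\frac t{\lambda^2}+\lambda+\|V\|_\infty+\frac{(H+A)\lambda}L .\tag{8.1}$$

**Convexity in a gap.** On $[x_j,x_{j+1}]$, let $\Psi=U_0+\sum_{i\ne j,j+1}G(\cdot-x_i)$. The function $G''$ is the periodization of $\beta/x^2$, and $\beta/x^2\ge m_L$. Hence
$$\Psi''\ge\mu+y'-CL^{-2}\ge\mu/2 .$$
We also have $\tilde U\le\Psi+C\lambda$ on the gap, and $\Psi(x_i)\le U_i(x_i)+C$ for $i=j,j+1$.

Let $d=x_{j+1}-x_j$. For $z$ in the gap and $|a-z|\le N$, (8.1) gives
$$\tilde U(z)\le\tilde U(a)+C\Lambda+C\mu(|a-z|+d)-\tfrac\mu4(z-x_j)(x_{j+1}-z).$$
Taking $z=a$ at the midpoint shows that $\mu d\le C\Lambda$. Consequently, for all real $z,a$,
$$|\tilde U(z)-\tilde U(a)|\le C\Lambda\,(1+|z-a|/L).\tag{8.2}$$

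**From the potential to the height.** We have
$$\tilde U'=-K_L(u*\mathsf p)+s-s*\mathsf p,\qquad\|s-s*\mathsf p\|_\infty\le C\Lambda/L .$$
Let $\chi_1=\chi/\int\chi$. The kernel $C_L*\chi_1$ is symmetric unimodal. Its integral is $1/\mu$, and its maximum is $O(\lambda)$, because $\hat K_L\ge\max(\mu,\beta\pi|k|)$. Therefore
$$\int|(C_L*\chi_1)'(x)|\,(1+|x|/L)\,dx\le C\lambda .$$
With (8.2), this gives $\|u*\mathsf p*\chi_1\|_\infty\le C\lambda\Lambda$.

The function $u(x)+2x$ is nondecreasing. So there is an interval of length $H/5$ on which $u$ keeps its sign and $|u|\ge H/2$. At its center, $|u*\mathsf p*\chi_1|\ge H/2-C$. Hence $H\le C\lambda\Lambda$. Absorbing the term $CH\lambda^2/L$ on the left gives $H\le t$.

For $\mathsf P_N^V$, take $s=0$ and $\mu=0$. Convexity of $\Psi$ directly gives $\operatorname{osc}\tilde U\le C\Lambda$. The function $u*\mathsf p$ is then a constant multiple of the conjugate function of $\tilde U$. The conjugation kernel convolved with $\chi_1$ has $L^1$ norm $O(\log N)$, and we conclude as before. ∎

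### 8.2. Proof of Lemma 4.1

Let $\phi=C_Ly$ and $s\in[0,1]$. We write $\langle\cdot\rangle_s$ for the expectation under $\mathsf P_{L,sy}$, and put $u=h-s\phi$. By (2.1), $\frac d{ds}W_L(sy)=\big\langle\int yu\big\rangle_s$.

**The transport.** Move each point by $t\psi$, where $\psi=\phi/(1+s\phi')$. We have $\psi^{(j)}\preceq L^{-j}$ for $j\le3$. To first order, $h$ changes by $-t\psi\,\mathcal C$.

The kernel $F(x,z)=G'(x-z)(\psi(x)-\psi(z))$ satisfies $F(x,x)=-\beta\psi'(x)$ and $\partial_x\partial_zF\preceq L^{-3}$. Expand $\mathcal C=(1+s\phi')+u'$, and use $G'*f'=-K_\infty f$. The terms containing $K_\infty\phi$ cancel, and the derivative of the energy at $t=0$ is
$$-\int yu+\sum_jV'(x_j)\psi(x_j)+\frac\beta2\sum_j\psi'(x_j)+\frac12\iint\partial_x\partial_zF\;u(x)u(z)+\int(\psi\cdot m_L*u)'\,u .$$
By the change of variables formula, its mean equals that of the Jacobian term $\sum_j\psi'(x_j)=-\int\psi''h$. Lemma 3.1 bounds the moments of $\|u\|_\infty$, so
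$$\mathbb E\Big\langle\int yu-\sum_jV'(x_j)\psi(x_j)\Big\rangle_s\preceq L^{-1}.$$

**The disorder term.** Let $\varepsilon^2\mathsf c(x-z)$ be the covariance of $V$. The function $\mathsf c$ is even and supported in $[-1,1]$. Let $\mathcal D=\mathcal C-\tilde{\mathcal C}$ be the difference of two independent samples in the same environment. Gaussian integration by parts and symmetrization give
$$\mathbb E\Big\langle\sum_jV'(x_j)\psi(x_j)\Big\rangle_s=-\frac{\varepsilon^2}4\,\mathbb E\Big\langle\iint(\psi(x)-\psi(z))\,\mathsf c'(x-z)\,d\mathcal D(x)\,d\mathcal D(z)\Big\rangle_s .$$
By Taylor's formula, up to an error $\preceq L^{-1}$, this equals
$$-\frac{\varepsilon^2}4\int\psi'(a)\,\mathbb E\langle\Xi_a\rangle_s\,da,\qquad\Xi_a=\iint1_{|x-a|\le1/2}\,(x-z)\,\mathsf c'(x-z)\,d\mathcal D(x)\,d\mathcal D(z).$$

The variable $\Xi_a$ depends only on the points in $B(a,2)$. The map $h\mapsto h(\cdot-a)-a$ sends the system with field $0$ to the system with field $-\mu_La$, in the translated environment. Modulo $\mu_L\mathbb Z$, this field belongs to $\mathcal Y$. By stationarity of the noise and (4.1),
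$$\mathbb E\langle\Xi_a\rangle_s-\mathbb E\langle\Xi_0\rangle_0\preceq\mathbb E\,\omega_{L_-}+L^{-1}.$$
Since $\int\psi'=0$ and $\|\psi'\|_{L^1}\preceq1$, the lemma follows by integrating over $s$. ∎

### 8.3. Proof of Lemma 5.1

(a) Let $T=\log(L'/\rho)=(\eta+o(1))\lambda$. Take $e=\mu e_0$, where
$$e_0(x)=\frac1T\int_\rho^{L'}\chi(x/t)\frac{dt}t,\qquad\text{so that}\qquad\hat e_0(k)=\frac1{T|k|}\int_{\rho|k|}^{L'|k|}\hat\chi .$$
Since $\int_0^\infty\hat\chi=\pi$, the quantity $T|k|\,\hat e_0(k)$ is:

- $O(L'|k|)$ for $|k|\le1/L'$;
- $\pi+O\big(\rho|k|+1/(L'|k|)\big)$ for $1/L'\le|k|\le1/\rho$;
- $O((\rho|k|)^{-n})$, for every $n$, for $|k|\ge1/\rho$.

For $L|k|\le1/\lambda$, both $\hat M$ and $\hat K_L$ equal $\mu(1+o(1))$. In that range,
$$\mu^2/\hat S(k)=(1+o(1))\big(\beta\pi|k|+O(1/L')\big).$$
The larger frequencies contribute $o(1/T)$ to $\|e\|_S^2$, by (2.3) and $\hat S\ge\hat M$. Summing over $k\in2\pi\mathbb Z/|\mathbb T'|$ gives
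$$\|e\|_S^2=\frac1{|\mathbb T'|}\sum_k\frac{\mu^2|\hat e_0(k)|^2}{\hat S(k)}=(1+o(1))\frac{\beta\pi^2}T .$$

(b) The smoothing kernel has integral $1$, and all its higher moments vanish. So $y'$ changes by at most
$$CL^p\|y'^{(p)}\|_\infty\preceq L^{-\eta p}/L'\le L^{-4}/L'.$$
The bounds on $\|a\|_L$ and on $a(0)$ follow from $a=y'+M*C_{L'}y'$ and (2.3). The same formula shows that the derivative of $a$ is $\preceq1/(LL')$.

The spectrum of $a$ lies in $[-2/L,2/L]$. Bernstein's inequality therefore gives $g^{(j)}\preceq L^{-\eta}L^{-1-j}$ for every fixed $j$. Since $g$ is supported in $B(0,2\rho)$, this bounds $\|g\|_L$ and $\|g\|_{L^1}$. Finally, by (2.3),
$$\|g\|_S^2\le CL\sum_{j\le q}L^{2j}\|g^{(j)}\|_{L^2}^2\preceq L^{-2\eta}.\qquad∎$$
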